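\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\cH{\mathcal{H}}
\def\F{\mathcal{F}}
\def\B{\mathcal{B}}
\def\eps{\varepsilon}
\def\mis{\mathrm{mis}}
\def\ex{\mathrm{ex}}

\title{Multi-stage containers and maximal independent sets in hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use fingerprints and containers, built in many stages, to study the hypergraph version of the Moon--Moser theorem. Let $\mu_k$ be the least number such that every $k$-uniform hypergraph on $n$ vertices has at most $\mu_k^n$ maximal independent sets. We:
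\begin{itemize}
\item[(i)] Prove that $\mu_k=2-\Theta(1/k)$. This settles the order of magnitude in a problem going back to Tomescu, and shows that disjoint cliques are not extremal for large $k$;
\item[(ii)] Improve the upper bound $\mu_k\le 2-1/k$ for every $k\geq 3$. For example, $\mu_3<1.597$, while disjoint cliques give $\mu_3>1.584$;
\item[(iii)] Show that there are $(2-r^{-2+o(1)})^{\ex(n,K_{r+1})}$ maximal $K_{r+1}$-free graphs on $n$ vertices, where $n\to\infty$ and then $r\to\infty$. This answers a question of Balogh and Pet\v{r}\'{\i}\v{c}kov\'a asymptotically in $r$.
\end{itemize}
The construction behind (i) also gives monotone depth-three circuits of size $2^{O(\sqrt{n\log\log n})}$ for the majority function.
\end{abstract}

\section{Introduction}
A structure to which nothing more can be added is often a maximal independent set in a suitable hypergraph. For instance, take the pairs in $[n]$ as vertices and the triangles as edges. The maximal independent sets of this hypergraph are the maximal triangle-free graphs on $[n]$. It is therefore useful to know how many maximal independent sets a hypergraph can have. For graphs, Moon and Moser~\cite{MM} showed that the answer is at most $3^{n/3}$, with equality for disjoint triangles. For $k$-uniform hypergraphs the problem goes back to Tomescu~\cite{Tom}. To our knowledge, even the rate at which the optimal base $\mu_k$ approaches $2$ has been unknown.

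The \emph{container method} originates with Kleitman and Winston~\cite{KW}, and was extended to hypergraphs by Balogh, Morris and Samotij~\cite{BMS} and by Saxton and Thomason~\cite{ST}. One reveals a part of an independent set, its \emph{fingerprint}, and deduces that the rest lies in a small \emph{container}. Balogh, Treglown and Wagner~\cite{BTW} solved several counting problems in the Boolean lattice in this way. Following Balogh, Mycroft and Treglown~\cite{BMT}, they emphasised that it pays to work in more than one stage. The later part of the fingerprint is drawn from the container given by the earlier part, and each stage is controlled by its own supersaturation estimate.

Our upper bound uses a random-order argument that resembles this scheme, with one stage for every vertex of the independent set. In Section~\ref{sec:mm} we prove our main result: for large $k$,
$$2-\frac{20}{k}\ \le\ \mu_k\ \le\ 2-\frac{\pi^2/6-o(1)}{k}.$$
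In Section~\ref{sec:clique} we count maximal $K_{r+1}$-free graphs. In Section~\ref{sec:maj} we turn to independent sets of maximum size and to monotone circuits. The order of $2-\mu_k$ is settled completely, but we do not find the leading constant. The two later applications leave logarithmic or smaller gaps, which we state as open questions.

The algorithm is described in Section~\ref{sec:alg}. Two themes recur. The first is that maximality supplies the supersaturation: every vertex outside a maximal independent set $I$ lies in an edge whose other vertices are all in $I$, and these edges make the containers shrink. The second is that fingerprints can also be used to build examples. We construct a dense antichain in the Boolean lattice whose members are certified to be maximal by fingerprints of geometrically decreasing sizes.

\section{Notation and preliminaries}
Let $[n]:=\{1,\dots,n\}$ and $(x)_i:=x(x-1)\cdots(x-i+1)$, with $(x)_0:=1$. The power set of $U$ is $\mathcal P(U)$. We write $\log$ for the logarithm to base $2$ and $\ln$ for the natural logarithm.

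A set of vertices of a hypergraph $\cH$ is \emph{independent} if it contains no edge. It is a \emph{maximal} independent set if no proper superset is independent. Let $\mis(\cH)$ be the number of maximal independent sets, and let $\mis_k(n)$ be the maximum of $\mis(\cH)$ over all $k$-uniform hypergraphs on $n$ vertices. Disjoint unions give $\mis_k(n+n')\ge\mis_k(n)\mis_k(n')$. So by Fekete's lemma,
\begin{equation}\label{eq:mu}
\mu_k:=\sup_n \mis_k(n)^{1/n}=\lim_{n\to\infty}\mis_k(n)^{1/n}.
\end{equation}

We need four standard facts.
\begin{fact}\label{f:binom}
If $1\le d\le n$ then $\sum_{i\le d}\binom ni\le (en/d)^d$.
\end{fact}
\begin{fact}\label{f:ent}
If $0<p<1$ and $c\in\mathbb R$ then $-p\ln p-(1-p)\ln(1-p)-cp\le\ln(1+e^{-c})$.
\end{fact}
\begin{fact}\label{f:beta}
Choose $t\in[0,1]$ uniformly, and then choose $J\sim\mathrm{Bin}(m,t)$. Then $J$ is uniform on $\{0,\dots,m\}$, and $\mathbb E[(J)_i\mid t]=(m)_i\,t^i$.
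\end{fact}
\begin{fact}[McDiarmid~\cite{McD}]\label{f:mcd}
Let $Z$ be a function of independent random variables, and suppose that changing the $i$th variable changes $Z$ by at most $c_i$. Then $\mathbb P(|Z-\mathbb EZ|\ge x)\le 2\exp(-2x^2/\sum_i c_i^2)$ for all $x>0$.
\end{fact}

\section{The multi-stage container algorithm}\label{sec:alg}
Let $\cH$ be a hypergraph with vertex set $V$. For an independent set $S$, put
$$f(S):=\{v\in V\setminus S: S\cup\{v\}\text{ is independent}\}.$$
Every independent set containing the fingerprint $S$ lies in the container $S\cup f(S)$. The Kleitman--Winston algorithm extends the fingerprint by a maximum degree rule. We have no control over degrees, so we use the random greedy rule instead.

\smallskip
\noindent{\bf The algorithm.} Start with $S_0:=\emptyset$. In Stage $j=0,1,2,\dots$ do the following:
\begin{itemize}
\item[(a)] If $f(S_j)=\emptyset$, output $S_j$ and stop;
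\item[(b)] Otherwise choose $v\in f(S_j)$ uniformly at random and set $S_{j+1}:=S_j\cup\{v\}$.
\end{itemize}

A maximal independent set whose containers are small is a likely output, so there cannot be many such sets. To make this precise, let $I$ be a maximal independent set. For $0\le j<|I|$, let $c_j(I)$ be the average of $|f(S)|$ over all $j$-element subsets $S$ of $I$. Note that $c_j(I)\ge |I|-j>0$.

\begin{lemma}\label{lem:cont}
Summing over all maximal independent sets $I$ of $\cH$, we have
$$\sum_I\ \prod_{j=0}^{|I|-1}\frac{|I|-j}{c_j(I)}\le 1.$$
\end{lemma}
\begin{proof}
Fix $I$ and let $s:=|I|$. Order $I$ uniformly at random, and let $T_j$ consist of the first $j$ elements. By summing over the $s!$ orders, we see that the algorithm outputs $I$ with probability
$$s!\ \mathbb E\prod_{j=0}^{s-1}\frac1{|f(T_j)|}\ \ge\ s!\exp\Big(-\sum_{j=0}^{s-1}\mathbb E\ln|f(T_j)|\Big)\ \ge\ s!\prod_{j=0}^{s-1}\frac1{c_j(I)}.$$
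Both inequalities are instances of Jensen's inequality. The output probabilities sum to $1$.
\end{proof}

Averaging over a random order is a familiar device. It appears in Radhakrishnan's proof of Br\'egman's theorem~\cite{Rad} and in the coding lemma of Paturi, Pudl\'ak and Zane~\cite{PPZ}. Gurumukhani, Paturi, Pudl\'ak, Saks and Talebanfard~\cite{GPPST} use a randomly ordered search tree for the related problem of listing the minimum-weight solutions of a $3$-CNF.

\section{The number of maximal independent sets in a hypergraph}\label{sec:mm}
\subsection{Tomescu's problem and the upper bound}
The Moon--Moser theorem says that $\mu_2=3^{1/3}$. In 1981 Tomescu~\cite{Tom} considered larger $k$. Disjoint complete $k$-uniform hypergraphs on $2k-1$ vertices show that
\begin{equation}\label{eq:tom}
\mu_k\ge\binom{2k-1}{k-1}^{1/(2k-1)}=2-(1+o(1))\frac{\ln k}{2k}.
\end{equation}
This is the natural candidate for the optimum, and we know of no earlier improvement on it for any $k$. It gives $\mu_3\ge 10^{1/5}>1.584$.

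In the other direction, Lonc and Truszczy\'nski~\cite{LT} bounded $\mu_3$ by about $1.6702$. Cochefert, Couturier, Gaspers and Kratsch~\cite{CCGK} studied general $k$ in the equivalent language of minimal transversals. The best earlier bound we know of is $\mu_k\le 2-1/k$, due to Fomin, Gaspers, Lokshtanov and Saurabh~\cite{FGLS}. Thus the order of $2-\mu_k$ lay between $1/k$ and $(\log k)/k$. We show that the former is correct.

\begin{theorem}\label{thm:main}
For all sufficiently large $k$,
$$2-\frac{20}{k}\le\mu_k\le 2-\frac{\pi^2/6-o(1)}{k}.$$
\end{theorem}

The upper bound follows from the next result, whose base is smaller than $2-1/k$ for all $k\ge3$.

\begin{theorem}\label{thm:upper}
For all $k\ge2$ and $n\ge1$,
$$\mis_k(n)\le\Big(1+e^{-\pi^2/(6k+6)}\Big)^n.$$
Moreover, $\mis_3(n)\le 1.597^n$.
\end{theorem}

The following lemma plays the role of a supersaturation result, for all stages at once.

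\begin{lemma}\label{lem:super}
Let $\cH$ be a $k$-uniform hypergraph on $n$ vertices with at least one edge. Let $I$ be a maximal independent set of size $s$, and put $\beta:=(n-s)/s$. Then $s\ge k-1$, and for $0\le j<s$,
$$\frac{c_j(I)}{s-j}\le 1+\beta\sum_{i=0}^{k-2}\frac{(j)_i}{(s-1)_i}.$$
\end{lemma}
\begin{proof}
For every $v\notin I$ there is a $(k-1)$-set $W_v\subseteq I$ such that $W_v\cup\{v\}$ is an edge. There is at least one such $v$, so $s\ge k-1$. A random $j$-subset $S$ of $I$ contains $W_v$ with probability $(j)_{k-1}/(s)_{k-1}$, and in that case $v\notin f(S)$. Hence
$$c_j(I)\le (s-j)+(n-s)\Big(1-\frac{(j)_{k-1}}{(s)_{k-1}}\Big).$$
The lemma now follows from the identity
$$1-\frac{(j)_{k-1}}{(s)_{k-1}}=\sum_{i=0}^{k-2}\Big(\frac{(j)_i}{(s)_i}-\frac{(j)_{i+1}}{(s)_{i+1}}\Big)=\frac{s-j}{s}\sum_{i=0}^{k-2}\frac{(j)_i}{(s-1)_i}.$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
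Let $\cH$ be a $k$-uniform hypergraph on $n$ vertices. We may assume that it has an edge. Define
$$P(t):=1+t+\dots+t^{k-2},\qquad \phi(\beta):=\int_0^1\ln(1+\beta P(t))\,dt,\qquad \gamma:=\sup_{\beta>0}\frac{\phi(\beta)}{1+\beta}.$$
Let $I$, $s$ and $\beta$ be as in Lemma~\ref{lem:super}. Take $t$ and $J$ from Fact~\ref{f:beta} with $m=s-1$. Applying Jensen's inequality conditionally on $t$ gives
$$\sum_{j=0}^{s-1}\ln\frac{c_j(I)}{s-j}\le s\,\mathbb E\ln\Big(1+\beta\sum_{i=0}^{k-2}\frac{(J)_i}{(s-1)_i}\Big)\le s\,\phi(\beta)=\frac{n\phi(\beta)}{1+\beta}\le\gamma n.$$
So every term in Lemma~\ref{lem:cont} is at least $e^{-\gamma n}$, and $\mis(\cH)\le e^{\gamma n}$. It remains to estimate $\gamma$. Note that $\phi$ is concave.

\begin{claim}\label{cl:beta}
If $0<\beta\le1$ then $\phi(\beta)/(1+\beta)\le\phi(1)/2$.
\end{claim}
To see this, let $\psi(x):=2x/(1+x)-\ln(1+x)$. Then $\psi'(x)=(1-x)/(1+x)^2\le 0$ for $x\ge1$. Since $1\le P(t)\le 1/(1-t)$,
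$$2\phi'(1)-\phi(1)=\int_0^1\psi(P(t))\,dt\ge\int_0^1\Big(\frac2{2-t}-\ln\frac{2-t}{1-t}\Big)dt=0.$$
By concavity, $\phi(\beta)\le\phi(1)-(1-\beta)\phi'(1)\le(1+\beta)\phi(1)/2$. This proves the claim.

\medskip
Now let $\beta\ge1$. Then $\beta/(1+\beta-t)\ge t$ for $0\le t<1$, so
$$1+\beta P(t)=\frac{1+\beta-t}{1-t}\Big(1-\frac{\beta t^{k-1}}{1+\beta-t}\Big)\le\frac{1+\beta-t}{1-t}\,(1-t^k).$$
Put $c:=\pi^2/(6k+6)$. We have
$$\int_0^1\ln\frac{1+\beta-t}{1-t}\,dt=(1+\beta)\ln(1+\beta)-\beta\ln\beta,\qquad \int_0^1\ln(1-t^k)\,dt=-\sum_{i\ge1}\frac1{i(ik+1)}\le-c.$$
With $p:=1/(1+\beta)$, Fact~\ref{f:ent} therefore gives
$$\frac{\phi(\beta)}{1+\beta}\le-p\ln p-(1-p)\ln(1-p)-cp\le\ln(1+e^{-c}).$$
Together with Claim~\ref{cl:beta}, this proves the first assertion.

For $k=3$ the integrals can be evaluated:
$$\phi(\beta)=\frac{(1+2\beta)\ln(1+2\beta)-(1+\beta)\ln(1+\beta)}{\beta}-1,\qquad \phi'(\beta)=\frac1\beta-\frac1{\beta^2}\ln\frac{1+2\beta}{1+\beta}.$$
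At $\beta=1.453$ these equal $1.14788\ldots$ and $0.46788\ldots$ respectively. The tangent at this point has both slope and intercept less than $0.4681$. By concavity, $\gamma\le0.4681<\ln1.597$.
\end{proof}

\subsection{A matching construction}\label{sec:constr}
The logarithm in (\ref{eq:tom}) is the price of prescribing how many vertices are chosen from each block of about $2k$ vertices. We will prescribe only the total over many blocks. To show that no vertex can be added to one block, we must then certify with few vertices that the other blocks already use up the rest of the total.

The next lemma provides fingerprints that report the size of a set. It uses the sharp threshold of a random monotone formula, an idea due to Talagrand~\cite{Tal} which O'Donnell and Wimmer~\cite{OW} used to approximate majority.

\begin{lemma}\label{lem:est}
Let $U$ be a non-empty finite set and let $d\ge1$ be an integer. There is a random function $g:\mathcal P(U)\to\mathbb Z$ with the following properties:
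\begin{itemize}
\item[(i)] If $X\subseteq Y$ then $g(X)\le g(Y)$;
\item[(ii)] Every $X\subseteq U$ has a subset $S$ with $|S|\le d$ and $g(S)=g(X)$;
\item[(iii)] $\mathbb P(g(X)=|X|)\ge \frac{d}{e(|X|+d)}$ for every $X\subseteq U$;
\item[(iv)] $\mathbb P(g(X)<|X|-E)\le\exp(-e^{dE/|U|})$ for every $X\subseteq U$ and every integer $E\ge1$.
\end{itemize}
\end{lemma}
We call a set $S$ as in (ii) a \emph{fingerprint} of $X$. Property (iv) is needed only in Section~\ref{sec:maj}.
\begin{proof}
Give the $d$-subsets $S$ of $U$ independent integer labels $\lambda(S)\ge d-1$, where
$$\mathbb P(\lambda(S)\le j)=\exp\Big(-1\Big/\binom{j+1}{d}\Big)\qquad\text{for all }j\ge d-1.$$
If $|X|<d$, put $g(X):=|X|$. Otherwise let $g(X)$ be the largest label of a $d$-subset of $X$. Then (i) and (ii) hold, and (iii) and (iv) are trivial when $|X|<d$.

Suppose that $w:=|X|\ge d$. For $j\ge d-1$ we have $\mathbb P(g(X)\le j)=\exp(-\binom wd/\binom{j+1}d)$. Therefore
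$$\mathbb P(g(X)=w)=e^{-1+d/(w+1)}-e^{-1}\ge\frac{d}{e(w+1)},$$
which gives (iii). The event in (iv) is impossible unless $w-E\ge d$. In that case its probability is $\exp(-\binom wd/\binom{w-E}d)$, and $\binom{w-E}d/\binom wd\le(1-E/w)^d\le e^{-dE/|U|}$.
\end{proof}

Let $k$ be large and set
$$m:=2\lceil\log\log k\rceil,\qquad b:=\lfloor 4(k-m)/5\rfloor,\qquad N:=2^mb,\qquad d_h:=\lceil b/2^{h+3}\rceil,\qquad E:=\lceil\log^6k\rceil.$$
Thus $\log^2k\le2^m\le4\log^2k$ and $2^m=(5/4+o(1))N/k$.

For $0\le h\le m$, split $[N]$ into $2^{m-h}$ intervals of length $2^hb$. These are the \emph{blocks of height $h$}. Each block of positive height is the union of two blocks of the previous height, which we call \emph{siblings}. Given a block $B$ of height $0$ and $0\le h<m$, let $U_h(B)$ be the sibling of the block of height $h$ that contains $B$. Then
\begin{equation}\label{eq:part}
B,\ U_0(B),\ \dots,\ U_{m-1}(B)\quad\text{is a partition of }[N].
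\end{equation}
Call $T\subseteq[N]$ \emph{thin} if there is a block $B$ of height $0$ with $|T\cap U_h(B)|\le d_h$ for all $h<m$. A thin set has size at most
$$b+\sum_{h<m}d_h\le 5b/4+m\le k.$$

Suppose that every block $U$ of height $h<m$ is given a function $g_U$ satisfying (i) and (ii) of Lemma~\ref{lem:est} with $d=d_h$. Call $X\subseteq[N]$ \emph{exact} if $|X|=N/2$ and $g_U(X\cap U)=|X\cap U|$ for all these blocks. Let $\F$ be the family of exact sets.

\begin{lemma}\label{lem:family}
The functions $g_U$ can be chosen so that:
\begin{itemize}
\item[(i)] $|\F|\ge 2^Ne^{-10N/k}$;
\item[(ii)] $g_U(Y)\ge|Y|-E$ for every block $U\ne[N]$ and every $Y\subseteq U$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose the functions independently, using Lemma~\ref{lem:est}. Fix $X$ of size $N/2$ and fix $h<m$. The average of $|X\cap U|$ over the blocks of height $h$ is $2^{h-1}b$. By Lemma~\ref{lem:est}(iii) and the AM--GM inequality, the probability that $g_U(X\cap U)=|X\cap U|$ for all blocks of height $h$ is at least
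$$\Big(\frac{d_h}{e(2^{h-1}b+d_h)}\Big)^{2^{m-h}}\ge(5e\cdot4^h)^{-2^{m-h}}.$$
The cost of a block grows only linearly in $h$ on the logarithmic scale, while the number of blocks halves at each step. Indeed,
$$\sum_{h\ge0}2^{-h}\ln(5e\cdot4^h)=2+2\ln20<7.992.$$
Also $\binom N{N/2}\ge2^N/(N+1)$ and $\ln(N+1)=o(2^m)$. Hence
$$\mathbb E|\F|\ge\binom N{N/2}e^{-7.992\cdot2^m}\ge2^Ne^{-(9.99+o(1))N/k}\ge 2^Ne^{-10N/k}+1.$$

A block $U$ of height $h<m$ has $|U|/d_h\le8\cdot4^h\le32\log^4k$. So by Lemma~\ref{lem:est}(iv) and a union bound, (ii) fails with probability at most
$$2^{m+1}2^N\exp\big(-e^{(\log^2k)/32}\big)\le2^{-N},$$
as $N\le4k\log^2k$. The outcomes in which (ii) fails thus contribute at most $1$ to $\mathbb E|\F|$. Some other outcome satisfies (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the lower bound remains. Take $\F$ from Lemma~\ref{lem:family}. Let $\cH$ be the hypergraph on $[N]$ whose edges are the $k$-sets contained in no member of $\F$. Every $X\in\F$ is independent, and we show that it is maximal.

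Let $v\notin X$, and let $B$ be the block of height $0$ containing $v$. For $h<m$ write $U_h:=U_h(B)$, and let $S_h$ be a fingerprint of $X\cap U_h$ for $g_{U_h}$. Put
$$T:=\{v\}\cup(X\cap B)\cup S_0\cup\dots\cup S_{m-1}.$$
This set is thin, so $|T|\le k$. Suppose that $T\subseteq X'$ for some $X'\in\F$. Then $|X'\cap B|>|X\cap B|$, and for every $h<m$,
$$|X'\cap U_h|=g_{U_h}(X'\cap U_h)\ge g_{U_h}(S_h)=g_{U_h}(X\cap U_h)=|X\cap U_h|.$$
By (\ref{eq:part}) we get $|X'|>|X|$, although both sets have size $N/2$. So $T$ lies in no member of $\F$. As $N/2\ge k$, we can extend $T$ to a $k$-subset of $X\cup\{v\}$, and this subset is an edge of $\cH$.

Thus $\mis(\cH)\ge|\F|$, and (\ref{eq:mu}) gives $\mu_k\ge2e^{-10/k}\ge2-20/k$.
\end{proof}

We have not optimised the constant $20$, and the construction beats (\ref{eq:tom}) only for very large $k$.

\begin{question}
Does $k(2-\mu_k)$ converge, and if so, to what? Is $\mu_3=10^{1/5}$?
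\end{question}

\section{Counting maximal $K_{r+1}$-free graphs}\label{sec:clique}
Let $M_{r+1}(n)$ be the number of maximal $K_{r+1}$-free graphs on $[n]$. Recall that the Tur\'an number is $\ex(n,K_{r+1})=(1-1/r+o(1))n^2/2$. Answering a question of Erd\H{o}s, Balogh and Pet\v{r}\'{\i}\v{c}kov\'a~\cite{BP} proved that $M_3(n)=2^{n^2/8+o(n^2)}$. They raised the problem for larger cliques, as did Balogh, Liu, Pet\v{r}\'{\i}\v{c}kov\'a and Sharifzadeh~\cite{BLPS}. The bounds recorded in these papers are
\begin{equation}\label{eq:AL}
\sqrt2-o(1)\le M_{r+1}(n)^{1/\ex(n,K_{r+1})}\le2-\eps_r
\end{equation}
for some $\eps_r>0$. The lower bound, which arose from discussions with Alon and \L uczak, is sharp for triangles. We show that it is sharp for no larger clique, and that the true base tends to $2$ at the rate $r^{-2+o(1)}$.

For $k\ge1$ put $\lambda_k:=2(k+1)^{-1/(2k)}(1+1/k)^{-1/2}$.

\begin{theorem}\label{thm:clique}
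For every fixed $r\ge3$, as $n\to\infty$,
$$\lambda_{\lfloor r^2/4\rfloor}-o(1)\le M_{r+1}(n)^{1/\ex(n,K_{r+1})}\le1+e^{-\pi^2/(3r^2+3r+6)}+o(1).$$
As $r\to\infty$, the two constants are $2-(8+o(1))(\ln r)/r^2$ and $2-(\pi^2/3+o(1))/r^2$.
\end{theorem}

The main novelty is the lower bound. An upper bound of the form $2-\Omega(1/r^2)$ would also follow by using~\cite{FGLS} in place of Theorem~\ref{thm:upper} below. We need the following well-known container theorem.

\begin{theorem}[\cite{BMS,ST}]\label{thm:hc}
Let $r\ge2$ and $\eps>0$, and let $n$ be sufficiently large. There is a collection of at most $2^{\eps n^2}$ graphs on $[n]$, each with at most $\ex(n,K_{r+1})+\eps n^2$ edges, such that every $K_{r+1}$-free graph on $[n]$ is a subgraph of one of them.
\end{theorem}

For the lower bound we need a hypergraph whose edges can be realised inside cliques. Fix $r\ge3$ and put $k:=\lfloor r^2/4\rfloor$. Let $A:=[r]\times[L]$, and call the first coordinate of an element its \emph{colour}. Let $\Omega$ be the set of pairs $(x,y)\in A^2$ whose colours differ. A \emph{box} is a product $X\times Y$, where $|X|=\lfloor r/2\rfloor$, $|Y|=\lceil r/2\rceil$ and $X\cup Y$ has one element of each colour. So each box is a $k$-subset of $\Omega$.

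\begin{lemma}\label{lem:box}
Let $\eps>0$ be small and let $L$ be sufficiently large. There is a family $\B$ of boxes such that the hypergraph $(\Omega,\B)$ has at least $(\lambda_k-\eps)^{|\Omega|}$ maximal independent sets.
\end{lemma}
\begin{proof}
All asymptotics here are as $L\to\infty$. By symmetry, every element of $\Omega$ lies in the same number $D=\Theta(L^{r-2})$ of boxes. For $I\subseteq\Omega$ and $\omega\in\Omega$, let $Z_\omega(I)$ count the boxes $Q\ni\omega$ with $Q\setminus\{\omega\}\subseteq I$. Call $I$ \emph{typical} if
$$\big||I|-|\Omega|/2\big|\le L^{-1/4}|\Omega|\qquad\text{and}\qquad|Z_\omega(I)-2^{1-k}D|\le L^{-1/4}D\ \text{ for all }\omega\in\Omega.$$

For a uniformly random $I$ we have $\mathbb EZ_\omega=2^{1-k}D$. There are $O(L)$ other pairs that agree with $\omega$ in one coordinate, and each shares $O(D/L)$ boxes with $\omega$. Each of the remaining $O(L^2)$ pairs shares $O(D/L^2)$ boxes with $\omega$. So Fact~\ref{f:mcd} applies with $\sum c_i^2=O(D^2/L)$, and the condition on $Z_\omega$ fails with probability at most $2e^{-c\sqrt L}$ for some $c=c(r)>0$. Since $|I|$ is also concentrated, at least half of all sets are typical.

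Put each box in $\B$ independently with probability $q:=2^{k-1}\ln(k+1)/D=o(1)$. Fix a typical $I$. The number of boxes contained in $I$ is
$$\frac1k\sum_{\omega\in I}Z_\omega(I)=(1+o(1))\frac{|\Omega|}{2k}\,2^{1-k}D.$$
The set $I$ is a maximal independent set if none of these is chosen and, for every $\omega\notin I$, at least one of the $Z_\omega(I)$ boxes $Q$ with $Q\setminus I=\{\omega\}$ is chosen. These conditions involve disjoint sets of boxes. So they all hold with probability
$$(k+1)^{-(1+o(1))|\Omega|/(2k)}\Big(1-\frac{1+o(1)}{k+1}\Big)^{(1/2+o(1))|\Omega|}=(\lambda_k/2+o(1))^{|\Omega|}.$$
The expected number of maximal independent sets is therefore at least $(\lambda_k+o(1))^{|\Omega|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
For the upper bound, let $C$ be one of the graphs in Theorem~\ref{thm:hc}. The copies of $K_{r+1}$ in $C$ form a $\binom{r+1}2$-uniform hypergraph on $E(C)$. Every maximal $K_{r+1}$-free graph contained in $C$ is a maximal independent set of this hypergraph. Apply Theorem~\ref{thm:upper}, sum over $C$ and let $\eps\to0$.

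For the lower bound, fix $\eps$, $L$ and $\B$ as in Lemma~\ref{lem:box}, and fix a large integer $t$. Take $t$ \emph{groups}, each consisting of $\ell$ disjoint copies of $A$, called \emph{clusters}. Build a graph $G$ with the following edges and no others.
\begin{itemize}
\item Inside each cluster, join every two vertices of different colours.
\item For all $i<j$, all clusters $C$ in group $i$ and all clusters $C'$ in group $j$, choose a maximal independent set $I_{C,C'}$ of $(\Omega,\B)$. Join the copy of $x$ in $C$ to the copy of $y$ in $C'$ whenever $(x,y)\in I_{C,C'}$.
\item For all $i<j$ and all $X\times Y\in\B$, add a new vertex $z_{i,j,X,Y}$. Join it to all copies of elements of $X$ in group $i$, and to all copies of elements of $Y$ in group $j$.
\end{itemize}
The number of new vertices does not depend on $\ell$. So, after adding a bounded number of isolated vertices, we may assume that $G$ has $n=t\ell rL+O(1)$ vertices.

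\begin{claim}
$G$ is $K_{r+1}$-free.
\end{claim}
The clusters together induce an $r$-partite graph, and the new vertices are pairwise non-adjacent. So a copy of $K_{r+1}$ would consist of one vertex $z_{i,j,X,Y}$ and an $r$-clique in its neighbourhood. Distinct clusters of a group have no edges between them. Hence this $r$-clique meets at most one cluster $C$ of group $i$ and at most one cluster $C'$ of group $j$. As $|X|+|Y|=r$, it consists of all of $X$ in $C$ and all of $Y$ in $C'$. But then $X\times Y\subseteq I_{C,C'}$, which contradicts independence. This proves the claim.

\medskip
Suppose that we add to $G$ the edge between $C$ and $C'$ given by some $\omega\in\Omega\setminus I_{C,C'}$. By maximality, $I_{C,C'}\cup\{\omega\}$ contains a box $X\times Y\in\B$, and we obtain a copy of $K_{r+1}$ through $z_{i,j,X,Y}$. So all the sets $I_{C,C'}$ can be read off from any maximal $K_{r+1}$-free graph containing $G$. Therefore
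$$M_{r+1}(n)\ge(\lambda_k-\eps)^{|\Omega|\ell^2\binom t2}.$$
As $|\Omega|=r(r-1)L^2$, the exponent is $(1-1/t+o(1))\ex(n,K_{r+1})$. Let $\eps\to0$ and $t\to\infty$.
\end{proof}

The sequence $\lambda_k$ is increasing and $\lambda_4>1.46$. So Theorem~\ref{thm:clique} improves the lower bound in (\ref{eq:AL}) for all $r\ge4$. The case $r=3$ needs a different example.

\begin{prop}
$M_4(n)^{1/\ex(n,K_4)}\ge3^{2/9}2^{1/6}-o(1)$, where $3^{2/9}2^{1/6}>1.43$.
\end{prop}
\begin{proof}
By setting aside a few isolated vertices, assume that $18$ divides $n$. Split $[n]$ into equal parts $V_1,V_2,V_3$. Cover $V_1$ by disjoint triangles and $V_3$ by a perfect matching. Making all choices uniformly and independently, join:
\begin{itemize}
\item each vertex of $V_2$ to two vertices of each triangle and to one end of each matching edge;
\item each vertex of $V_3$ to one vertex of each triangle.
\end{itemize}
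The common neighbourhood of an edge in $V_1$ is independent, and that of an edge in $V_3$ lies in $V_1$. Since $V_2$ is independent, the graph is $K_4$-free.

Every edge in $V_1$ and vertex in $V_3$ have a common neighbour in $V_2$, except with exponentially small probability. Likewise, every edge in $V_3$ and vertex in $V_2$ have a common neighbour in $V_1$. When these events occur, adding any edge between different parts creates a $K_4$. So almost all of the $3^{2n^2/27}2^{n^2/18}$ outcomes extend to pairwise distinct maximal $K_4$-free graphs.
\end{proof}

\begin{question}
Is the factor $\ln r$ in the lower bound of Theorem~\ref{thm:clique} necessary?
\end{question}
The construction of Section~\ref{sec:constr} does not answer this, because its edges need not fit inside cliques.

\section{Maximum independent sets and monotone circuits}\label{sec:maj}
The hypergraph in Section~\ref{sec:constr} may have independent sets larger than $N/2$. At a small cost we can rule these out.

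\begin{theorem}\label{thm:maximum}
For every sufficiently large $k$ there is a hypergraph on $N\le4k\log^2k$ vertices with the following properties:
\begin{itemize}
\item[(i)] It has $2^{O(k)}$ edges, each of size at most $k$;
\item[(ii)] It has at least $2^{N-O(N\log\log k/k)}$ independent sets of size $N/2$;
\item[(iii)] It has no independent set of size greater than $N/2$.
\end{itemize}
\end{theorem}
\begin{proof}
We use the notation of Section~\ref{sec:constr} and the family $\F$ of Lemma~\ref{lem:family}. Classify the members of $\F$ by the residues modulo $2E$ of their intersection sizes with the $2^m$ blocks of height $0$. Let $\F'$ be a largest class. Then each block $U$ has a residue $a_U$ such that $|X\cap U|\equiv a_U\pmod{2E}$ for all $X\in\F'$. Take as edges the thin sets contained in no member of $\F'$.

By Fact~\ref{f:binom}, the number of thin sets is at most $2^{m+b}\prod_{h<m}(8e\cdot4^h)^{d_h}=2^{O(k)}$. This gives (i). The members of $\F'$ are independent and $|\F'|\ge(2E)^{-2^m}|\F|$. This gives (ii).

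For (iii), let $Y\subseteq[N]$ with $|Y|>N/2$. We descend through the blocks, maintaining a block $U$, an integer $v\equiv a_U\pmod{2E}$ and a set $T\subseteq Y\setminus U$ such that
\begin{equation}\label{eq:inv}
|Y\cap U|>v,\qquad\text{while}\qquad|X\cap U|\le v\ \text{ whenever }T\subseteq X\in\F'.
\end{equation}
Initially $U=[N]$, $v=N/2$ and $T=\emptyset$.

Suppose that $U$ splits into siblings $W_1,W_2$. Choose integers $v_1,v_2$ with $v_1+v_2=v$ and $v_i\equiv a_{W_i}\pmod{2E}$, and put $x_i:=|Y\cap W_i|-v_i$. Replacing $(v_1,v_2)$ by $(v_1\pm2E,v_2\mp2E)$ changes $x_1-x_2$ by $4E$. So, relabelling the siblings if necessary, we may assume that $0\le x_1-x_2\le2E$. As $x_1+x_2>0$, we have $x_1>0$ and $x_2>-E$.

Add to $T$ a fingerprint of $Y\cap W_2$ for $g_{W_2}$. If $X\in\F'$ contains the new set $T$, then Lemma~\ref{lem:family}(ii) gives
$$|X\cap W_2|=g_{W_2}(X\cap W_2)\ge g_{W_2}(Y\cap W_2)\ge v_2+x_2-E>v_2-2E.$$
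The congruence condition forces $|X\cap W_2|\ge v_2$, and so $|X\cap W_1|\le v_1$. Thus (\ref{eq:inv}) holds for $W_1$ and $v_1$.

When $U$ has height $0$, the set $T\cup(Y\cap U)$ is thin. By (\ref{eq:inv}) it lies in no member of $\F'$. So it is an edge contained in $Y$.
\end{proof}

The \emph{majority function} takes the value $1$ at $z\in\{0,1\}^n$ precisely when $\sum_iz_i\ge n/2$. A \emph{monotone depth-three circuit} here means an OR of ANDs of ORs of unnegated variables, and its \emph{size} is its number of gates.

Guessing the weights of disjoint blocks of variables gives such circuits of size $2^{O(\sqrt{n\log n})}$ for majority, while size $2^{\Omega(\sqrt n)}$ is necessary. Whether the logarithm is needed is an old question; see~\cite{Bop,HJP,GPPST}. We know of no earlier improvement to the order of the exponent for monotone circuits. We claim nothing new for circuits with negations. We recall an announcement by Lecomte and Ramakrishnan of size $2^{O(\sqrt n)}$ in that model, but have not checked it and do not use it.

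\begin{theorem}
Majority on $n$ variables has monotone depth-three circuits of size $2^{O(\sqrt{n\log\log n})}$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:maximum} with $k:=\lceil\sqrt{n\log\log n}\rceil$. Since $N=o(n)$, we may assume that $N$ divides $n$: add fewer than $N$ variables, and fix them to suitable constants at the end. Let $\cH$ consist of $n/N$ disjoint copies of the hypergraph, and define
$$\Phi(z):=\bigwedge_{T\in E(\cH)}\ \bigvee_{i\in T}z_i.$$
This formula has $2^{O(k)}$ gates, and it accepts $z$ if and only if $\{i:z_i=0\}$ is independent. So it rejects every input of weight less than $n/2$. It accepts a proportion $\delta\ge2^{-O(n\log\log k/k)}=2^{-O(k)}$ of the inputs of weight $n/2$.

Take the OR of $\lceil n/\delta\rceil$ copies of $\Phi$, each with its variables permuted independently and uniformly at random. A given input of weight $n/2$ is rejected with probability at most $e^{-n}$. So for some choice of the permutations, every input of weight $n/2$ is accepted. By monotonicity the resulting circuit computes majority, and its size is $2^{O(k)}$.
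\end{proof}

\begin{question}
Can the factor $\log\log k$ be removed from Theorem~\ref{thm:maximum}?
\end{question}

\end{document}
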